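\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\bR}{\mathbb R}
\newcommand{\bM}{\mathbb M}
\newcommand{\bE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\de}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dive}{\operatorname{div}}

\title[Mean-field limits without Fourier positivity]{Sharp Mean-Field Limits for Repulsive Coulomb-Type Interactions without Fourier Positivity}
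\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mean-field limit of $N$ particles in $\bR^d$, $d\ge2$, whose pair potential $g$ is as singular as the Coulomb potential. We assume only pointwise bounds on the derivatives of $g$ and repulsion at short distances. The potential may be anisotropic, and its Fourier transform may vanish or change sign, so the modulated energy need not be coercive. We prove convergence on the whole lifespan of a smooth solution of the limiting equation. The result covers gradient flows with possibly degenerate mobility, Hamiltonian flows, and Newtonian dynamics with monokinetic data. It propagates the optimal rate $N^{-1/d}$ for first-order systems.

For first-order systems in the plane, we obtain
\[
W_2(\mu^N_t,\rho_t)\le Ce^{Ct}\,W_2(\mu^N_0,\rho_0)
\]
with no condition on the initial energy or on the separation of the particles. This applies to unregularized edge dislocations of one sign moving by glide. The proofs combine two estimates. The modulated energy controls close pairs up to a Wasserstein error, and close pairs control the growth of a smooth substitute for the Wasserstein distance.
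\end{abstract}

\maketitle

\section{Introduction}

Deriving continuum equations from interacting particles is a basic problem of mathematical physics. Let $d\ge2$, let $g\colon\bR^d\setminus\{0\}\to\bR$ be an even potential, and let $\bM$ be a real $d\times d$ matrix such that
\begin{equation}\label{e:mobility}
\xi\cdot\bM\xi\ge0\qquad\text{for all }\xi\in\bR^d.
\end{equation}
We consider the system
\begin{equation}\label{e:ode}
\dot x_i=-\frac1N\sum_{j\ne i}\bM\nabla g(x_i-x_j),\qquad 1\le i\le N.
\end{equation}
A symmetric $\bM$ gives a gradient flow, as for vortices in a superconductor or dislocations in a crystal. An antisymmetric $\bM$ gives a Hamiltonian flow, as for point vortices in an ideal fluid. The mean-field problem asks whether the empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{x_i(t)}$ stays close to the solution of
\begin{equation}\label{e:pde}
\partial_t\rho+\dive(\rho v)=0,\qquad v=-\bM\nabla g*\rho,
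\end{equation}
if it is close initially. For smooth $g$, this is classical \cite{Dobrushin}. For forces of size $|x|^{-\alpha}$ with $\alpha<d-1$, it follows from Wasserstein estimates for suitably separated particles, and the sign of the interaction plays no role \cite{Hauray,CCH}. The Coulomb exponent $\alpha=d-1$ is critical, because $\nabla^2g$ then ceases to be locally integrable.

The main tool at this exponent is the \emph{modulated energy} of Duerinckx \cite{Duerinckx} and Serfaty \cite{Serfaty}. For distinct points $x_1,\dots,x_N$ and a probability density $\rho$, put $\nu=\mu^N-\rho$ and
\begin{equation}\label{e:F}
\sF\coloneqq\iint_{x\ne y}g(x-y)\de\nu(x)\de\nu(y).
\end{equation}
Along \eqref{e:ode} and \eqref{e:pde}, one has $\ddt\sF\le\sK[v]$, where
\begin{equation}\label{e:K}
\sK[V]\coloneqq\iint_{x\ne y}\bigl(V(x)-V(y)\bigr)\cdot\nabla g(x-y)\de\nu(x)\de\nu(y)
\end{equation}
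is the \emph{commutator} associated with a vector field $V$. The method needs $\sF$ to control both $\sK[v]$ and the distance from $\mu^N$ to $\rho$. Both requirements are conditions on the Fourier transform $\widehat g$. Nguyen, Rosenzweig and Serfaty \cite{NRS} assume that $\widehat g$ is comparable to a power of $|\xi|$. Bresch, Jabin and Wang \cite{BJW} assume that $\widehat g$ is nonnegative and controls its own gradient.

Repulsion in physical space does not imply these conditions. For the interaction between edge dislocations, $\widehat g$ vanishes on a line. A shear turns wave vectors off that line, so the commutator is not bounded by the energy. For more strongly anisotropic potentials, $\widehat g$ changes sign, and $\sF$ can be negative or zero when $\mu^N$ is far from $\rho$. Yet \eqref{e:pde} is locally well posed in smooth classes in all these cases, since $\rho\mapsto\nabla v$ has order zero. This raises the question studied here: at the Coulomb singularity, is repulsion alone enough for the mean-field limit to hold as long as the limiting solution is smooth?

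We show that it is. Our first observation is that an indefinite $\sF$ still controls the energy of pairs of particles that are unusually close, up to an error of order $W_2(\mu^N,\rho)^2$. Here $W_2$ is the quadratic Wasserstein distance. Our second observation is that $W_2^2$ has a smooth substitute whose time derivative is a commutator plus harmless terms, and that close pairs are the only part of a commutator not controlled by $W_2^2$. The sum of the two functionals therefore obeys a Gr\"onwall inequality.

All our hypotheses on the potential are pointwise.

\begin{assumption}[Coulomb size and repulsion]\label{a:kernel}
The potential $g\in C^\infty(\bR^d\setminus\{0\})$ is even and has the following properties.
\begin{enumerate}
\item \textbf{Size.} For every $k\ge1$, there is $C_k$ such that $|\nabla^kg(x)|\le C_k|x|^{2-d-k}$ for all $x\ne0$.
\item \textbf{Repulsion at short distances.} There are $\kappa,C_0>0$ such that
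\[
g(x)-g(y)\ge\kappa\int_{|x|}^{|y|}s^{1-d}\de s-C_0|y|^{2-d},\qquad 0<|x|\le|y|\le1.
\]
\end{enumerate}
\end{assumption}

When $d\ge3$ and (1) holds, condition (2) says exactly that $\liminf_{x\to0}|x|^{d-2}g(x)>0$. When $d=2$, it holds if $g(x)+\kappa\log|x|$ is bounded near the origin. We fix the additive constant by $g(e_1)=0$. For $N\ge2$, we measure the error by
\begin{equation}\label{e:E}
\sW\coloneqq W_2(\mu^N,\rho),\qquad
\sE\coloneqq\sW^2+|\sF|+\varepsilon_N,\qquad
\varepsilon_N\coloneqq
\begin{cases}N^{-1}\log N,&d=2,\\ N^{-2/d},&d\ge3.\end{cases}
\end{equation}

\subsection{Main results}

The paper makes three contributions.
\begin{enumerate}
\item Theorem~\ref{thm:first} gives the mean-field limit for \eqref{e:ode} under Assumption~\ref{a:kernel}. Corollary~\ref{cor:random} shows that, for random data, the error stays of the order of the initial sampling error.
\item Theorem~\ref{thm:newton} derives the pressureless Euler system from Newton's equations for the same potentials.
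\item Theorem~\ref{thm:ineq} provides the functional inequalities behind both results. They hold for every configuration of distinct points.
\end{enumerate}

\subsubsection{First-order dynamics}

\begin{theorem}\label{thm:first}
Suppose that Assumption~\ref{a:kernel} and \eqref{e:mobility} hold. Let $\rho\in C([0,T];C^2(\bR^d))$ solve \eqref{e:pde}, where each $\rho_t$ is a probability density supported in $B(0,\Lambda)$ with $\|\rho_t\|_{C^2}\le\Lambda$. Let $x_1(0),\dots,x_N(0)$ be distinct points with barycenter in $B(0,\Lambda)$. Then the solution of \eqref{e:ode} exists on $[0,T]$ without collisions, and
\begin{equation}\label{e:main}
\sE(t)\le Ce^{Ct}\sE(0),\qquad 0\le t\le T.
\end{equation}
If $d=2$, then also
\begin{equation}\label{e:planar}
\sW(t)\le Ce^{Ct}\sW(0).
\end{equation}
Up to the first collision, \eqref{e:planar} holds for every matrix $\bM$ and without part~(2) of Assumption~\ref{a:kernel}. Here $C$ depends only on $g$, $\bM$ and $\Lambda$.
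\end{theorem}

The theorem requires no restriction on $T$, no lower bound on $\rho$, and no hypothesis on the minimal distance between particles. The condition $\sE(0)\to0$ does not depend on the choice of $g$; see \eqref{e:equiv}. It amounts to convergence in $W_2$ together with convergence to zero of the usual Coulomb modulated energy.

\begin{corollary}[Propagation of the sampling error]\label{cor:random}
Adopt the assumptions of Theorem~\ref{thm:first}. Let the $x_i(0)$ be independent, with laws $\rho_i$ satisfying $N^{-1}\sum_i\rho_i=\rho_0$. Then
\[
\bE\sup_{0\le t\le T}\sW(t)^2\le Ce^{CT}\,\bE\,\sW(0)^2 .
\]
The $\rho_i$ can be chosen so that $\bE\,\sW(0)^2\le CN^{-2/d}$.
\end{corollary}

The choice $\rho_i=\rho_0$ gives propagation of chaos. The order $N^{-2/d}$ cannot be improved, because $\sW\ge cN^{-1/d}$ for every configuration by Lemma~\ref{lem:count}.

For the exact Coulomb potential, convergence is due to Serfaty \cite{Serfaty}, and the sharp error $\varepsilon_N$ to Rosenzweig and Serfaty \cite{RS}. Planar point vortices had been treated earlier by Schochet \cite{Schochet}. The closest work that uses no Fourier positivity is that of Nguyen and Serfaty \cite{NS}. Their multiscale mollification metric applies to general forces, including attractive and non-potential ones. At the Coulomb singularity, it gives convergence up to the maximal time of smooth existence in dimensions one and two, and for a short time in dimensions $d\ge3$. They show that collisions make the latter restriction unavoidable for a class of attractive forces. Theorem~\ref{thm:first} removes this restriction for repulsive potentials. In the plane, our contribution is the linear estimate \eqref{e:planar} in the Wasserstein distance alone.

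\subsubsection{Newtonian dynamics}

We next consider Newton's equations
\begin{equation}\label{e:newton}
\ddot x_i=-\frac1N\sum_{j\ne i}\nabla g(x_i-x_j).
\end{equation}
For monokinetic data, the expected limit is
\begin{equation}\label{e:euler}
\partial_t\rho+\dive(\rho v)=0,\qquad \partial_tv+(v\cdot\nabla)v=-\nabla g*\rho .
\end{equation}
The velocity error is $\sH\coloneqq N^{-1}\sum_i|\dot x_i-v(x_i)|^2$.

\begin{theorem}[Monokinetic limit]\label{thm:newton}
Suppose that Assumption~\ref{a:kernel} holds. Let $(\rho,v)$ solve \eqref{e:euler} on $[0,T]\times\bR^d$, with $v\in C^1$ and $|\nabla v|\le\Lambda$. Suppose that $\rho_t$ is a weakly continuous family of probability densities, bounded by $\Lambda$ and supported in $B(0,\Lambda)$. Then every solution of \eqref{e:newton} with distinct initial positions exists on $[0,T]$, and
\[
\sH(t)+\sE(t)\le Ce^{Ct}\bigl(\sH(0)+\sE(0)\bigr).
\]
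Here $C$ depends only on $g$ and $\Lambda$.
\end{theorem}

For Coulomb and Riesz potentials, this limit was proved by Duerinckx and Serfaty in the appendix to \cite{Serfaty}.

\subsubsection{Functional inequalities}

Let
\begin{equation}\label{e:P}
P_i\coloneqq\frac1N\sum_{j\ne i}\nabla g(x_i-x_j)-\nabla g*\rho(x_i)
\end{equation}
denote the error in the field at $x_i$. The preceding results follow from a static statement.

\begin{theorem}\label{thm:ineq}
Suppose that Assumption~\ref{a:kernel} holds. There is $A=A(g,\Lambda)$ with the following property. For every compactly supported probability density $\rho\le\Lambda$, all distinct points $x_1,\dots,x_N$, and every Lipschitz vector field $V$,
\begin{align}
\sF&\ge-A(\sW^2+\varepsilon_N),\label{e:lower}\\
|\sK[V]|&\le A\Lip(V)\,\sE,\label{e:comm}\\
\Bigl|\frac1N\sum_iV(x_i)\cdot P_i\Bigr|&\le A\Lip(V)\,\sE+A\|V\|_{L^2(\rho)}\sW.\label{e:force}
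\end{align}
If $d=2$, then \eqref{e:comm} and \eqref{e:force} hold with $\sW^2$ in place of $\sE$, and without part~(2) of Assumption~\ref{a:kernel}.
\end{theorem}

We briefly explain the mechanism. In \cite{Serfaty}, each particle is smeared at a radius set by its nearest neighbor. We instead smear it at the distance over which an optimal plan transports its mass. The smeared measure is then within $C\sW$ of $\rho$ in $\dot H^{-1}$. This is a version of Loeper's inequality \cite{Loeper} that needs a density bound on only one of the two measures. Consequently, the smeared energy and the smeared commutator are both $O(\sW^2)$, whatever the sign of $\widehat g$. Undoing the smearing costs a further $O(\sW^2)$, apart from self-interactions and from pairs closer than their smearing radius. By repulsion, such pairs contribute to $\sF$ with a positive sign, and this contribution dominates their contribution to $\sK[V]$.

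The exponent $2-d$ is essential in this argument. We make no claim about more singular potentials, about charges of both signs, or about the Vlasov limit for data that are not monokinetic.

\subsection{Examples of potentials satisfying Assumption~\ref{a:kernel}}

\subsubsection{Edge dislocations}

Parallel edge dislocations with Burgers vector $e_1$ interact through
\[
g(x)=-\log|x|+\frac{x_1^2}{|x|^2},\qquad x\in\bR^2,
\]
up to an additive constant. Away from the origin, $\widehat g$ is a positive multiple of $\xi_2^2/|\xi|^4$ \cite{MRS}. Glide corresponds to the degenerate mobility $\bM=e_1\otimes e_1$, and \eqref{e:pde} becomes
\[
\partial_t\rho+\partial_1\bigl(\rho\,(\tau*\rho)\bigr)=0,\qquad \tau(x)=\frac{x_1(x_1^2-x_2^2)}{|x|^4}.
\]
This is the one-sign case of the Groma--Balogh model \cite{GB}. Garroni, van Meurs, Peletier and Scardia \cite{GMPS} study the discrete-to-continuum limit with both signs and a regularized interaction. For one sign, \eqref{e:planar} needs neither a regularization nor a lower bound on the spacing of the glide planes.

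\subsubsection{Anisotropic Coulomb potentials}

Let $\Psi$ be a smooth even function on the unit sphere. Assumption~\ref{a:kernel} holds for
\[
g(x)=-\log|x|+\Psi(x/|x|)\quad(d=2),\qquad
g(x)=\frac{\Psi(x/|x|)}{|x|^{d-2}}\quad(d\ge3,\ \min\Psi>0).
\]
The second family contains $|x|^{2-d}+\alpha x_1^2|x|^{-d}$ for every $\alpha>-1$; see \cite{CMMRSV}. The Fourier transform of this potential is a positive multiple of
\[
\frac{(d-2+\alpha)|\xi|^2-2\alpha\xi_1^2}{|\xi|^4},
\]
which changes sign for $\alpha>d-2$. A sign condition on $\Psi$ is needed to exclude collisions when $d\ge3$. Indeed, if $\min\Psi<0$ and $\bM=I$, two particles aligned with a minimizing direction of $\Psi$ collide in finite time.

\section{Stability of the flows: proof of Theorems~\ref{thm:first} and~\ref{thm:newton}}

In this section, we take Theorem~\ref{thm:ineq} for granted and derive the dynamical results. Constants $C,c>0$ depend only on $g$, $\bM$ and $\Lambda$.

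In both theorems, $\rho_t$ is transported by the flow of a continuous field $v$ that is Lipschitz in space. Put
\[
w_i\coloneqq\dot x_i-v(x_i).
\]
As long as the particles are distinct, we have the identity of \cite{Serfaty},
\begin{equation}\label{e:Fdot}
\ddt\sF=\sK[v]+\frac2N\sum_iw_i\cdot P_i .
\end{equation}
To check it, expand
\begin{equation}\label{e:expand}
\sF=\frac1{N^2}\sum_{i\ne j}g(x_i-x_j)-\frac2N\sum_ig*\rho(x_i)+\int(g*\rho)\,\rho .
\end{equation}
Since $\nabla g$ is locally integrable and $\rho$ is bounded with compact support, $g*\rho$ is $C^1$ in $(t,x)$. Thus
\[
\ddt\,g*\rho(x_i)=\int\bigl(\dot x_i-v(y)\bigr)\cdot\nabla g(x_i-y)\rho(y)\de y .
\]
The last term of \eqref{e:expand} can be differentiated in Lagrangian coordinates, because the flow is bi-Lipschitz and $|(v(x)-v(y))\cdot\nabla g(x-y)|\le C|x-y|^{2-d}$. Substituting $\dot x_i=v(x_i)+w_i$ gives \eqref{e:Fdot}.

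\subsection{A smooth substitute for the Wasserstein distance}

The derivative of $\sW^2$ tests the $w_i$ against the gradient of a Kantorovich potential, which need not be Lipschitz. We therefore use a dual problem with smoother test functions. Let $\cL$ be the set of $\phi\in C^1(\bR^d)$ with $\Lip(\nabla\phi)\le1$, and define
\begin{equation}\label{e:Z}
\sZ\coloneqq\sup_{\phi\in\cL}J(\phi),\qquad
J(\phi)\coloneqq\int\phi\de\nu-\int|\nabla\phi|^2\rho .
\end{equation}
This is a penalized Zolotarev distance. The lower bound below is related to the comparison of Wasserstein and Zolotarev distances in \cite{Rio,BB}.

\begin{lemma}\label{lem:Z}
We have $\sW^2/64\le\sZ\le\sW^2$. The supremum in \eqref{e:Z} is attained, and every maximizer $\phi$ satisfies
\begin{equation}\label{e:maximizer}
\|\nabla\phi\|_{L^2(\rho)}\le2\sW,\qquad
0\le\int\phi\de\nu\le3\sW^2,\qquad
2\int\nabla\phi\,\rho=\int x\de\nu(x).
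\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be an optimal plan, with $x\sim\mu^N$ and $y\sim\rho$. For $\phi\in\cL$, put $a=\|\nabla\phi\|_{L^2(\rho)}$. Expanding $\phi(x)$ about $y$ gives
\begin{equation}\label{e:taylor}
\int\phi\de\nu\le a\sW+\tfrac12\sW^2 .
\end{equation}
Hence $\sZ\le\sW^2$. Moreover, $J(\phi)\ge0$ implies the first two assertions of \eqref{e:maximizer}. Since $J(0)=0$ and we may normalize $\phi(0)=0$, a maximizer exists by the Arzel\`a--Ascoli theorem. Adding linear functions to it gives the third assertion.

For the lower bound, take a convex lower semicontinuous function $u$ with $x\in\partial u(y)$ for $\pi$-almost every $(x,y)$. Its Moreau envelope $U(p)=\inf_z\{u(z)+|p-z|^2/2\}$ is $C^1$, satisfies $0\le\nabla^2U\le I$, and has $\nabla U(x+y)=x$ for such pairs. Thus $\psi(z)=U(2z)-|z|^2$ satisfies
\[
\Lip(\nabla\psi)\le2,\qquad \nabla\psi\Bigl(\frac{x+y}2\Bigr)=x-y .
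\]
Expansion about the midpoint gives $\psi(x)-\psi(y)\ge|x-y|^2/2$ and $|\nabla\psi(y)|\le2|x-y|$. Therefore
\[
\sZ\ge J(\psi/16)\ge\Bigl(\frac1{32}-\frac4{256}\Bigr)\sW^2=\frac{\sW^2}{64}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Zdot}
Let $\rho$ and the initial points be as in Theorem~\ref{thm:first}. Assume only part~(1) of Assumption~\ref{a:kernel}, and let $\bM$ be any matrix. Then $\sZ$ is locally Lipschitz on the interval of existence of \eqref{e:ode}. At almost every time, a maximizer $\phi$ in \eqref{e:Z} satisfies
\begin{equation}\label{e:Zdot}
\ddt\sZ\le C\sW^2+\frac1N\sum_i\nabla\phi(x_i)\cdot w_i .
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla g$ is odd, the barycenters of $\mu^N_t$ and $\rho_t$ are constant. The last identity in \eqref{e:maximizer} then shows that every maximizer, at every time, satisfies
\begin{equation}\label{e:growth}
|\nabla\phi(x)|\le C(1+|x|).
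\end{equation}
On compact time intervals, $t\mapsto J_t(\phi)$ is Lipschitz, uniformly over the $\phi\in\cL$ that obey \eqref{e:growth}. So $\sZ$ is locally Lipschitz.

We also have
\[
|v|+|\nabla v|+(1+|x|)|\nabla^2v|\le C .
\]
For $|x|\le2\Lambda+1$, this follows by putting the derivatives on $\rho$, and otherwise by putting them on $g$. Fix a time $t>0$ at which $\sZ$ is differentiable, and a maximizer $\phi$ at that time. For small $h>0$, let $\Phi$ be the flow map of $v$ from time $t-h$ to time $t$. Then
\[
|\Phi(x)-x|+|\nabla\Phi(x)-I|+(1+|x|)|\nabla^2\Phi(x)|\le Ch .
\]
By \eqref{e:growth}, the gradient of $\phi\circ\Phi$ has Lipschitz constant at most $1+Ch$. For a large constant $C'$, the function $\phi_h=e^{-C'h}\phi\circ\Phi$ therefore lies in $\cL$ and satisfies $|\nabla\phi_h|\le|\nabla\phi|\circ\Phi$. Moreover,
\[
\Phi_\#\rho_{t-h}=\rho_t,\qquad \Phi(x_i(t-h))=x_i(t)-hw_i(t)+o(h).
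\]
It follows that
\[
\sZ(t-h)\ge J_{t-h}(\phi_h)
\ge\sZ(t)-C'h\int\phi\de\nu_t-\frac hN\sum_i\nabla\phi(x_i)\cdot w_i+o(h).
\]
We conclude by using \eqref{e:maximizer} and letting $h\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:first} and Corollary~\ref{cor:random}}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
We work on the maximal subinterval of $[0,T]$ on which \eqref{e:ode} has a solution. Here $w_i=-\bM P_i$. By \eqref{e:Fdot}, \eqref{e:mobility} and \eqref{e:comm},
\begin{equation}\label{e:Fbound}
\ddt\sF\le\sK[v]\le C\sE .
\end{equation}
Apply \eqref{e:force} to $V=\bM^{\mathsf T}\nabla\phi$, with $\phi$ as in Lemma~\ref{lem:Zdot}. This field has $\Lip(V)\le C$ and $\|V\|_{L^2(\rho)}\le C\sW$, so
\begin{equation}\label{e:Zbound}
\ddt\sZ\le C\sE .
\end{equation}
Set
\[
\sG\coloneqq\sF+(2A+1)(64\sZ+\varepsilon_N).
\]
By \eqref{e:lower},
\begin{equation}\label{e:absF}
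|\sF|\le\sF+2A(\sW^2+\varepsilon_N).
\end{equation}
Together with Lemma~\ref{lem:Z}, this gives $\sE\le\sG\le C\sE$. Hence $\ddt\sG\le C\sG$ by \eqref{e:Fbound} and \eqref{e:Zbound}, and Gr\"onwall's inequality yields \eqref{e:main}.

For fixed $N$, the bound on $\sW$ keeps the particles in a bounded set. The bound on $\sF$ and \eqref{e:expand} then bound $\sum_{i\ne j}g(x_i-x_j)$ from above. The potential is bounded below on bounded sets and tends to $+\infty$ at the origin. So the particles stay uniformly separated, and the solution extends to $[0,T]$.

If $d=2$, the last assertion of Theorem~\ref{thm:ineq} improves \eqref{e:Zbound} to $\ddt\sZ\le C\sW^2\le C\sZ$. This uses neither \eqref{e:mobility} nor repulsion. Lemma~\ref{lem:Z} now gives \eqref{e:planar}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Almost surely, the initial points are distinct and lie in $B(0,\Lambda)$. For $d=2$, the first assertion follows from \eqref{e:planar}. For $d\ge3$, independence and \eqref{e:expand} give
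\[
\bE\,\sF(0)=-\frac1{N^2}\sum_i\iint g(x-y)\de\rho_i(x)\de\rho_i(y)\le\frac CN .
\]
By Lemma~\ref{lem:count}, $N^{-1}\le\varepsilon_N\le C\sW(0)^2$. Hence \eqref{e:absF} gives $\bE\,\sE(0)\le C\,\bE\,\sW(0)^2$, and we apply \eqref{e:main}.

For the second assertion, take a $1/d$-H\"older map from $[0,1]$ onto a cube containing $B(0,\Lambda)$. Lift $\rho_0$ to $[0,1]$ by a Borel right inverse. The lift has no atoms, so $[0,1]$ splits into $N$ intervals of mass $1/N$, with lengths $\ell_i$. Let $\rho_i$ be the normalized image of the $i$-th piece. Its support has diameter at most $C\ell_i^{1/d}$. By concavity, almost surely,
\[
\sW(0)^2\le\frac CN\sum_i\ell_i^{2/d}\le CN^{-2/d}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:newton}}

In the second-order problem, the kinetic term controls the growth of the transport cost directly, as in \cite{FK}.

\begin{proof}[Proof of Theorem~\ref{thm:newton}]
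Equations \eqref{e:newton} and \eqref{e:euler} give $\dot w_i=-P_i-(w_i\cdot\nabla)v(x_i)$. The terms containing $P_i$ cancel against those in \eqref{e:Fdot}. Thus, by \eqref{e:comm},
\[
\ddt(\sH+\sF)\le C\sH+\sK[v]\le C(\sH+\sE).
\]
Write an optimal plan at time zero as $N^{-1}\sum_i\delta_{x_i(0)}\otimes\rho_i$. Let $\Phi_t$ be the flow of $v$, and set
\[
\sQ(t)\coloneqq\frac1N\sum_i\int|x_i(t)-\Phi_t(y)|^2\de\rho_i(y).
\]
Then $\sQ\ge\sW^2$, with equality at $t=0$, and $\ddt\sQ\le C\sQ+\sH$. By \eqref{e:absF}, the functional
\[
\sG\coloneqq\sH+\sF+(2A+1)(\sQ+\varepsilon_N)
\]
is comparable to $\sH+\sE+\sQ$. Hence $\ddt\sG\le C\sG$, which gives the estimate. For fixed $N$, it also bounds the positions and velocities and keeps the particles separated, as in the proof of Theorem~\ref{thm:first}. The solution therefore exists on $[0,T]$.
\end{proof}

\section{Close pairs and the modulated energy: proof of Theorem~\ref{thm:ineq}}

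Throughout this section, $\rho$ and the points $x_i$ are fixed, and constants depend only on $g$ and $\Lambda$. Section~\ref{s:prelim} defines the smearing, Section~\ref{s:aux} proves three estimates for it, and Section~\ref{s:proof} combines them.

\subsection{Preliminaries for Theorem~\ref{thm:ineq}}\label{s:prelim}

Write an optimal plan between $\mu^N$ and $\rho$ as $N^{-1}\sum_i\delta_{x_i}\otimes\rho_i$. The $\rho_i$ are probability measures with average $\rho$. Define the \emph{transport radii} by
\[
r_i^2\coloneqq\int|x_i-y|^2\de\rho_i(y),\qquad r_{ij}\coloneqq\max\{r_i,r_j\}.
\]
They are positive, and $N^{-1}\sum_ir_i^2=\sW^2$. For $r>0$, put
\[
\Gamma_r(z)\coloneqq\mathbf 1_{\{|z|<r\}}\int_{|z|}^rs^{1-d}\de s,\qquad
\omega_r(z)\coloneqq\frac{r^3}{(r+|z|)^{d+1}} .
\]
By scaling,
\begin{equation}\label{e:integrals}
\int(\Gamma_r+\omega_r)\de z=Cr^2,\qquad \int\frac{\Gamma_r+\omega_r}{|z|}\de z=Cr .
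\end{equation}
The \emph{energy of close pairs} is
\[
\sS\coloneqq\frac1{N^2}\sum_{i\ne j}\Gamma_{r_{ij}}(x_i-x_j)\ge0 .
\]
It does not depend on $g$.

Fix an even function $\eta\in C_c^\infty(B(0,1))$ with integral one whose moments of orders one and two vanish. For example, take $\eta(x)=\frac13(2^{d+2}\chi(2x)-\chi(x))$, where $\chi$ is a radial bump of integral one. The vanishing second moments prevent a logarithmic loss from distant pairs. Write $\eta_r=r^{-d}\eta(\cdot/r)$, and define
\[
\eta^i\coloneqq\eta_{r_i}(\cdot-x_i),\qquad
f\coloneqq\frac1N\sum_i\eta^i-\rho,\qquad
g_i\coloneqq g*\eta_{r_i},\qquad g_{ij}\coloneqq g*\eta_{r_i}*\eta_{r_j}.
\]
The function $f$ is bounded, has compact support, and has integral zero. For such functions, we use the norm
\[
\|f\|_{\dot H^{-1}}\coloneqq\sup\Bigl\{\int f\phi:\ \phi\in C^1(\bR^d),\ \|\nabla\phi\|_2\le1\Bigr\}.
\]

\subsection{Auxiliary lemmas for Theorem~\ref{thm:ineq}}\label{s:aux}

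The first lemma says that the particles with transport radius at most $R$ have bounded density at scale $R$.

\begin{lemma}[Counting]\label{lem:count}
For all $x\in\bR^d$ and $R>0$,
\begin{equation}\label{e:count}
\#\{j:\ r_j\le R,\ |x_j-x|\le R\}\le CNR^d .
\end{equation}
Consequently, $r_i\ge cN^{-1/d}$ for every $i$, we have $\sW\ge cN^{-1/d}$, and
\begin{equation}\label{e:omega}
\frac1{N^2}\sum_{i,j}\omega_{r_{ij}}(x_i-x_j)\le C\sW^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Chebyshev's inequality, each index counted in \eqref{e:count} satisfies $\rho_j(B(x,3R))\ge3/4$. Since $\sum_j\rho_j=N\rho\le N\Lambda$, this proves \eqref{e:count}. The choice $x=x_i$, $R=r_i$ gives the lower bounds. Summing \eqref{e:count} over the radii $2^kr_i$, we find
\[
\frac1N\sum_{j:\,r_j\le r_i}\omega_{r_i}(x_i-x_j)
\le C\sum_{k\ge0}r_i^{2-d}\,2^{-k(d+1)}(2^kr_i)^d\le Cr_i^2 .
\]
Averaging over $i$ and using symmetry gives \eqref{e:omega}.
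\end{proof}

\begin{lemma}[The smeared measure]\label{lem:smear}
We have
\[
\|f\|_{\dot H^{-1}}\le C\sW,\qquad \Bigl\|\frac1N\sum_ir_i|\eta^i|\Bigr\|_2\le C\sW .
\]
\end{lemma}

\begin{proof}
Let $\phi\in C^1$ with $\nabla\phi\in L^2$. Put $H=\cM|\nabla\phi|$, where $\cM$ is the centered maximal operator, and let $H_i=\|H\|_{L^2(\rho_i)}$. By Chebyshev's inequality, there is a point $y_i$ with $|y_i-x_i|\le2r_i$ and $H(y_i)\le2H_i$. Since $|\eta^i|\le Cr_i^{-d}\mathbf 1_{B(y_i,3r_i)}$, Lemma~\ref{lem:pointwise} gives
\[
\Bigl|\int\phi\,\eta^i-\phi(y_i)\Bigr|\le Cr_iH_i
\]
and
\[
\int|\phi-\phi(y_i)|\de\rho_i\le C\int|y-y_i|\bigl(H(y)+2H_i\bigr)\de\rho_i(y)\le Cr_iH_i .
\]
By the Cauchy--Schwarz inequality and the maximal theorem,
\[
\Bigl|\int f\phi\Bigr|\le\frac CN\sum_ir_iH_i\le C\sW\|H\|_{L^2(\rho)}\le C\sW\|\nabla\phi\|_2 .
\]

For the second estimate, take $\psi\in L^2$ and make the same choices with $H=\cM|\psi|$. Then $\int|\psi||\eta^i|\le CH(y_i)\le CH_i$. Therefore $N^{-1}\sum_ir_i\int|\psi||\eta^i|\le C\sW\|\psi\|_2$, and we conclude by duality.
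\end{proof}

\begin{lemma}[The smeared potential]\label{lem:kernel}
Let $\theta=\eta_r$, or let $\theta=\eta_r*\eta_{r'}$ with $r'\le r$. Under part~(1) of Assumption~\ref{a:kernel}, for every $z\ne0$,
\begin{align}
|g-g*\theta|(z)&\le C\bigl(\Gamma_r(z)+\omega_r(z)\bigr),\label{e:k1}\\
|z|\,|\nabla g-\nabla g*\theta|(z)&\le C\bigl((d-2)\Gamma_r(z)+\omega_r(z)\bigr),\label{e:k2}\\
|g*\theta(0)|&\le|g(re_1)|+Cr^{2-d}.\label{e:k3}
\end{align}
If part~(2) also holds, then
\begin{equation}\label{e:k4}
(g-g*\theta)(z)\ge\kappa\,\Gamma_r(z)-C\omega_r(z)-Cr^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\theta$ is supported in $B(0,2r)$ and bounded by $Cr^{-d}$. Convolution with $\theta$ fixes all polynomials of degree at most two. For $|z|\ge4r$, Taylor's formula and the bounds on $\nabla^3g$ and $\nabla^4g$ show that the left-hand sides of \eqref{e:k1} and \eqref{e:k2} are at most $Cr^3|z|^{-d-1}\le C\omega_r(z)$.

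For $0<|y|\le6r$, integrate $\nabla g$ along a ray and then along the sphere of radius $r$. This gives
\begin{equation}\label{e:osc}
|g(y)-g(re_1)|\le C\bigl(\Gamma_r(y)+r^{2-d}\bigr).
\end{equation}
Using \eqref{e:integrals} and $|\nabla g(y)|\le C|y|^{1-d}$, we deduce that
\begin{equation}\label{e:near}
|g*\theta(z)-g(re_1)|+r|\nabla g*\theta(z)|\le Cr^{2-d}\le C\omega_r(z),\qquad |z|\le4r .
\end{equation}
Estimates \eqref{e:k1} and \eqref{e:k3} follow. So does \eqref{e:k2}, because
\[
|z||\nabla g(z)|\le C|z|^{2-d}\le C\bigl((d-2)\Gamma_r(z)+r^{2-d}\bigr).
\]

For $|z|\ge r$, \eqref{e:k4} follows from \eqref{e:k1}. For $|z|<r\le1$, it follows from \eqref{e:near} and repulsion with $y=re_1$. Finally, suppose that $|z|<r$ and $r>1$. Repulsion with $y=e_1$ gives $g\ge\kappa\Gamma_1-C_0$ on the unit ball. We also have $|g(y)|\le C(1+\log r)$ for $1\le|y|\le r$, and $\Gamma_r\le\Gamma_1+\log r$. Hence $g(z)-g(re_1)\ge\kappa\Gamma_r(z)-Cr^2$, and \eqref{e:near} applies again.
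\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
We begin with the energy. Expanding $\int(g*f)f$ and subtracting from \eqref{e:expand}, we obtain
\begin{equation}\label{e:decomp}
\begin{split}
\sF={}&\frac1{N^2}\sum_{i\ne j}(g-g_{ij})(x_i-x_j)\\
&+\int(g*f)f-\frac2N\sum_i(g-g_i)*\rho(x_i)-\frac1{N^2}\sum_ig_{ii}(0).
\end{split}
\end{equation}
Consider the three terms on the second line. The first is $O(\sW^2)$ by Lemmas~\ref{lem:smear} and~\ref{lem:CM}. The second is $O(\sW^2)$ by \eqref{e:k1}, \eqref{e:integrals} and $\rho\le\Lambda$. For the third, \eqref{e:k3} gives
\[
|g_{ii}(0)|\le
\begin{cases}C(1+|\log r_i|),&d=2,\\ C(1+r_i^{2-d}),&d\ge3.\end{cases}
\]
Since $r_i\ge cN^{-1/d}$, the third term is $O(\sW^2+\varepsilon_N)$.

On the first line of \eqref{e:decomp}, apply \eqref{e:k1} and \eqref{e:k4} with $r=r_{ij}$. By \eqref{e:omega} and the bound $N^{-2}\sum_{i,j}r_{ij}^2\le2\sW^2$,
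\[
\kappa\,\sS-C(\sW^2+\varepsilon_N)\le\sF\le C(\sS+\sW^2+\varepsilon_N).
\]
This proves \eqref{e:lower}. It also shows that
\begin{equation}\label{e:equiv}
c\,\sE\le\sS+\sW^2+\varepsilon_N\le C\,\sE .
\end{equation}

We turn to the commutator. From here on, repulsion enters only through \eqref{e:equiv}. Let $L=\Lip(V)$, and set
\[
q\coloneqq\frac1N\sum_iV(x_i)\eta^i-V\rho,\qquad
\widetilde\sK\coloneqq2\int q\cdot(\nabla g*f).
\]
The kernels $\nabla g$, $\nabla g_i$ and $\nabla g_{ij}$ are odd. Expanding and symmetrizing therefore gives
\[
\begin{split}
\sK[V]-\widetilde\sK={}&\frac1{N^2}\sum_{i\ne j}\bigl(V(x_i)-V(x_j)\bigr)\cdot(\nabla g-\nabla g_{ij})(x_i-x_j)\\
&-\frac2N\sum_i\int\bigl(V(x_i)-V(y)\bigr)\cdot(\nabla g-\nabla g_i)(x_i-y)\rho(y)\de y .
\end{split}
\]
By \eqref{e:k2}, \eqref{e:omega} and \eqref{e:integrals}, this difference is at most $CL((d-2)\sS+\sW^2)$ in absolute value. Next,
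\[
|q-Vf|\le\frac LN\sum_ir_i|\eta^i| .
\]
Lemmas~\ref{lem:smear} and~\ref{lem:CM} then give
\[
|\widetilde\sK|\le2\Bigl|\int fV\cdot(\nabla g*f)\Bigr|+2\|q-Vf\|_2\|\nabla g*f\|_2\le CL\sW^2 .
\]
We have shown that
\begin{equation}\label{e:Kfinal}
|\sK[V]|\le CL\bigl((d-2)\sS+\sW^2\bigr).
\end{equation}
This is the planar form of \eqref{e:comm} when $d=2$. In general, \eqref{e:comm} follows from \eqref{e:equiv}.

It remains to estimate the force. By \eqref{e:P} and the oddness of $\nabla g$,
\begin{equation}\label{e:forcedecomp}
\begin{split}
\frac1N\sum_iV(x_i)\cdot P_i={}&\frac12\sK[V]+\int V\cdot(\nabla g*f)\,\rho\\
&+\frac1N\sum_i\int V(y)\cdot(\nabla g-\nabla g_i)(y-x_i)\rho(y)\de y .
\end{split}
\end{equation}
The second term is at most $C\|V\|_{L^2(\rho)}\sW$ in absolute value, by Lemmas~\ref{lem:smear} and~\ref{lem:CM}. In the last term, use $|V(y)|\le|V(x_i)|+L|y-x_i|$. By \eqref{e:k2} and \eqref{e:integrals}, this term is bounded by
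\[
\frac CN\sum_i\bigl(r_i|V(x_i)|+Lr_i^2\bigr)\le C\sW\|V\|_{L^2(\mu^N)}+CL\sW^2 .
\]
The optimal plan gives $\|V\|_{L^2(\mu^N)}\le\|V\|_{L^2(\rho)}+L\sW$. Inserting these bounds and \eqref{e:Kfinal} into \eqref{e:forcedecomp} proves \eqref{e:force}, including its planar form.
\end{proof}

\appendix

\section{Tools from harmonic analysis}

The following pointwise inequalities are standard; see \cite{Hajlasz}.

\begin{lemma}\label{lem:pointwise}
Let $\phi\in C^1(\bR^d)$ and $H=\cM|\nabla\phi|$. For all $y,y'\in\bR^d$ and $R>0$,
\[
\frac1{|B(y,R)|}\int_{B(y,R)}|\phi-\phi(y)|\le R\,H(y),\qquad
|\phi(y)-\phi(y')|\le C_d|y-y'|\bigl(H(y)+H(y')\bigr).
\]
\end{lemma}

\begin{proof}
For the first inequality, average $|\phi(y+z)-\phi(y)|\le R\int_0^1|\nabla\phi(y+\tau z)|\de\tau$ over $|z|<R$. For the second, take $R=|y-y'|$ and compare both values with the mean of $\phi$ over $B(y,R)\subset B(y',2R)$.
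\end{proof}

We also use the Coifman--Meyer form of Calder\'on's commutator theorem \cite{CM}; see also \cite[Section~3.6]{Taylor}. It states that if $|\partial^\alpha p(\xi)|\le B_\alpha(1+|\xi|)^{1-|\alpha|}$ for every $\alpha$, then every bounded Lipschitz function $b$ satisfies
\begin{equation}\label{e:calderon}
\bigl\|[b,p(D)]\bigr\|_{L^2\to L^2}\le C\bigl(\|b\|_\infty+\|\nabla b\|_\infty\bigr),
\end{equation}
where $C$ depends only on $d$ and the $B_\alpha$. The use of Calder\'on-type commutators in modulated energy estimates goes back to \cite{NRS}. We include the short deduction of the form we need.

\begin{lemma}\label{lem:CM}
Let $g$ be even and satisfy part~(1) of Assumption~\ref{a:kernel}. Let $f$ be real, bounded and compactly supported, with integral zero, and let $V$ be a Lipschitz vector field. Then
\[
\|\nabla g*f\|_2^2+\Bigl|\int(g*f)f\Bigr|\le C\|f\|_{\dot H^{-1}}^2,\qquad
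\Bigl|\int fV\cdot(\nabla g*f)\Bigr|\le C\Lip(V)\|f\|_{\dot H^{-1}}^2,
\]
where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
Let $k$ be a component of $\nabla g$. A smooth radial partition of unity gives $k=\sum_{j\in\mathbb Z}k_j$, where $k_j$ is odd and supported in $2^{j-1}\le|x|\le2^{j+1}$. Integration by parts shows that, for all $\alpha$ and $m$,
\[
|\partial^\alpha\widehat{k_j}(\xi)|\le C_{\alpha,m}2^{j(1+|\alpha|)}(1+2^j|\xi|)^{-m}.
\]
Let $T_n$ be convolution with $\sum_{|j|\le n}k_j$. This operator is skew-adjoint, and its symbol $\sigma_n$ satisfies
\begin{equation}\label{e:symbol}
|\partial^\alpha\sigma_n(\xi)|\le C_\alpha(2^{-n}+|\xi|)^{-1-|\alpha|}
\end{equation}
uniformly in $n$. In particular, the operators $\partial_lT_n$ are uniformly bounded on $L^2$. Also, $T_nf\to k*f$ locally uniformly.

Write $f=\dive h$ with $h=\nabla\Delta^{-1}f\in H^1$, so that $\|h\|_2\le\|f\|_{\dot H^{-1}}$. Then $\|T_nf\|_2\le C\|h\|_2$, and Fatou's lemma gives $\|\nabla g*f\|_2\le C\|f\|_{\dot H^{-1}}$. Testing $f$ against the $C^1$ function $g*f$ completes the first estimate.

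For the second, let $b$ be the component of $V$ that multiplies $k*f$. By truncation and mollification, we may assume that $b$ is smooth and bounded, with bounded derivatives. We have $2\int fb\,T_nf=\langle f,[b,T_n]f\rangle$. Since $f=\dive h$, it is enough to bound the operators
\[
\partial_l[b,T_n]\partial_m=[b,\partial_lT_n\partial_m]+(\partial_lb)\,T_n\partial_m+\partial_lT_n\,(\partial_mb)
\]
on $L^2$. The last two terms have norm at most $C\|\nabla b\|_\infty$. Let $p_n$ be the symbol of $\partial_lT_n\partial_m$. By \eqref{e:symbol}, the symbols $\widetilde p_n(\xi)=2^np_n(2^{-n}\xi)$ satisfy the hypothesis of \eqref{e:calderon} uniformly in $n$. A dilation conjugates $[b,p_n(D)]$ to $[2^{-n}b(2^n\cdot),\widetilde p_n(D)]$. Its norm is therefore at most $C(2^{-n}\|b\|_\infty+\|\nabla b\|_\infty)$. Letting $n\to\infty$ and summing over the components finishes the proof.
\end{proof}

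\end{document}
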